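\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\d{{\rm d}}

\begin{document}

\title{Finiteness Theorems on Equal Lengths in Elliptical Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\tt Abstract.} {\it We prove that, up to similarity and with finitely many exceptions, an ellipse has at most one pair of families of periodic billiard trajectories of the same length. In particular, the number of coincidences in the primitive length spectrum of a non-circular ellipse is bounded by an absolute constant. We also show that a coincidence involving the period $n$ forces the eccentricity to be algebraic of degree $\gg n^{1/5}$, and that in a given non-circular ellipse only finitely many pairs of families have commensurable lengths. The proofs treat these questions as unlikely intersections. The main new ingredient is a bound for the height of an ellipse in which two lengths coincide.}

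\section{Introduction}

The lengths of the periodic trajectories of a billiard make up its {\it length spectrum}. They are tied to the eigenvalues of the Laplacian through the singularities of the wave trace. When two trajectories have the same length, their contributions to the trace are superposed and may cancel, so one needs to know how often this happens.

For an ellipse the periodic trajectories have been understood since Poncelet and Jacobi, and their lengths are explicit elliptic integrals. The question of coincidences has nevertheless remained open. In the words of H. Hezari and S. Zelditch \cite{HZ}, the multiplicity of the length spectrum is {\it ``largely unknown for the ellipse. Without length spectral simplicity one cannot work with the wave trace invariants.''}

\medskip

{\tt Earlier results}. V. Guillemin and R. Melrose \cite{GM} observed that the lengths of the trajectories which turn once, close enough to the boundary, are simple; see also E. Amiran \cite{Am}. I. Koval \cite{K} needed a non-incidence condition on the lengths for his theorem on spectral rigidity, and used their analytic dependence on the eccentricity to show that it rarely fails. In the opposite direction, Koval and A. Vig \cite[\S 5]{KV} constructed ellipses in which two different caustics give the same length, a phenomenon which they call a {\it resonance}. These works do not limit the number of resonances that an ellipse may have.

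\medskip

{\tt Aim of the paper}. An ellipse depends on one parameter up to similarity, and a resonance imposes one equation on it. So one resonance can be arranged, whereas a second one ought to be an accident. We shall prove that, taking all ellipses and all periods together, only finitely many such accidents occur.

\subsection{Main statements}\

\smallskip

{\tt The setting}. We exclude circles and work up to similarity. So an {\it ellipse} will be
\[
x^2+\frac{y^2}{u}=1,\qquad 0<u<1,
\]
where $1-u$ is the square of the eccentricity. A periodic trajectory either runs along one of the axes, or has all its sides tangent to a confocal ellipse or hyperbola, its {\it caustic}. In the second case all the trajectories with that caustic are periodic, with the same period and the same length. We call {\it family} the set of these trajectories, and we count each axis as one more family. The {\it period} (number of bounces) and the {\it length} of a family refer to a trajectory travelled once.

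A {\it resonance} is an unordered pair of distinct families of the same length. Its {\it period} is the larger of the two periods.

\begin{thm}\label{T.one}
Only finitely many ellipses have more than one resonance, and each of them has only finitely many resonances.
\end{thm}

Hence the number of resonances of an ellipse is bounded by an absolute constant. Also, outside a finite set of ellipses no three families have the same length.

\begin{small}
\begin{rem}\label{R.sharp} {\tt One resonance does occur}. The theorem is sharp, because infinitely many ellipses have a resonance. For a reduced fraction $p/n<1/2$, let $L(p/n)$ be the largest perimeter of an inscribed $n$-gon which winds $p$ times. By Birkhoff's theorem this is the length of a family of period $n$, and it is continuous for $0<u\le 1$. Going four times forth and back along the major axis gives $L(4/9)\ge 16$. On the other hand $L(3/n)$ is at most three times the perimeter of the ellipse, so it is less than $16$ for small $u$. For $u=1$ we have $L(4/9)<18$, while $L(3/n)\to 6\pi>18$. Therefore, for each large $n$ prime to $3$, some ellipse has $L(3/n)=L(4/9)$. By Theorem \ref{T.one}, infinitely many ellipses arise in this way.
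\end{rem}
\end{small}

The second result says that even a single resonance is a strong arithmetical constraint.

\begin{thm}\label{T.degree}
There is an absolute constant $c>0$ with the following property. If an ellipse has a resonance of period $n$, then $u$ is algebraic and $[\Q(u):\Q]\ge c\,n^{1/5}$. For each $d$, only finitely many ellipses with $[\Q(u):\Q]\le d$ have a resonance.
\end{thm}

For example, for all but finitely many rational eccentricities the families have pairwise distinct lengths.

The full length spectrum also contains the lengths of trajectories travelled several times. Its coincidences come from families whose lengths have a rational ratio. Here we obtain finiteness for each ellipse separately.

\begin{thm}\label{T.comm}
In any ellipse, only finitely many pairs of distinct families have commensurable lengths. If the eccentricity is transcendental there is no such pair.
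\end{thm}

Thus the full length spectrum is simple outside the integer multiples of finitely many numbers. We do not prove that the bound in Theorem \ref{T.comm} is independent of the ellipse; see \S\ref{S.final}.

\medskip

{\tt About the proofs}. A caustic determines a point $P$ on an elliptic curve, and periodicity means that $P$ is torsion. The length of a trajectory with $n$ bounces is $\pm 2nZ(P)$, where $Z$ is Hecke's Eisenstein series of weight one. Hence resonances can be conjugated by the Galois group.

We follow the strategy of D. Masser and U. Zannier \cite{MZ}, which compares a lower bound for the number of conjugates with an upper bound coming from o-minimality. It was extended by H. Schmidt \cite{Sch} to additive extensions of elliptic schemes over a curve, where $Z$ also appears. P. Corvaja and Zannier \cite{CZ} applied unlikely intersections to positions and directions of shots on a fixed elliptical table; two of their independence arguments are used in Lemma \ref{L.pair} below.

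The difficulty in Theorems \ref{T.one} and \ref{T.degree} is that the table varies. Each new caustic brings one torsion condition and one parameter, so the torsion conditions never bound the height of $u$. But the lower bound for the number of conjugates depends on this height. We shall bound the height by means of the equality of lengths itself.

At a place where $u$ is small, each length has an expansion whose first two coefficients are integers. As in Runge's method, $u$ can then be no smaller than a power of a certain non-zero integer $R$. The trouble is that $R$ changes with the place. However, at places which account for half of the height, $R$ is determined by three valuations, and these are bounded by the very inequality just mentioned. So $R$ takes few values, and the height bound follows.

\section{Preliminaries and auxiliary results}\label{S.pre}

We denote by $h$ the absolute logarithmic Weil height. Implied constants are absolute unless a dependence is indicated.

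\subsection{The elliptic curve of a caustic}
The conics confocal with our ellipse are
\[
C_\lambda:\qquad \frac{x^2}{1-\lambda}+\frac{y^2}{u-\lambda}=1,
\]
and the caustics correspond to $\lambda\in(0,u)\cup(u,1)$. We shall allow any complex numbers $u\ne0,1$ and $\lambda\neq 0,1,u$. Put $\sigma=(1+u+\lambda)/3$ and $e_1=\sigma-1$, $e_2=\sigma-u$, $e_3=\sigma-\lambda$. Consider
\[
E:\ Y^2=4(X-e_1)(X-e_2)(X-e_3),\qquad P=(\sigma,2\sqrt{u\lambda}),\qquad T_i=(e_i,0).
\]
The sign of $P$ will not matter. We have $2P\ne0$ and
\begin{equation}\label{E.diff}
X(P)-X(T_1)=1,\qquad X(P)-X(T_2)=u,\qquad X(P)-X(T_3)=\lambda .
\end{equation}
Let $j$ be the invariant of $E$ and $\Lambda$ the period lattice of $\d X/Y$. A Legendre model is
\begin{equation}\label{E.leg}
y^2=x(x-1)(x-c),\qquad c=\frac{1-\lambda}{1-u},\qquad x(P)=\frac1{1-u},
\end{equation}
and the period lattice of $\d x/2y$ is $\sqrt{1-u}\,\Lambda$.

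For fixed $u$, the point $P$ is not identically torsion. Indeed, at $\lambda=0$ the curve is still smooth and $P$ acquires order $2$, whereas a torsion section has constant order. So {\it for given $u$ there are only finitely many $\lambda$ for which $P$ has a given order}.

\subsection{Hecke's function and the length of a trajectory}
Let $\wp,\zeta$ be the Weierstrass functions of $\Lambda$, and let $\eta:\C\to\C$ be the $\R$-linear map with $\zeta(z+\omega)=\zeta(z)+\eta(\omega)$ for $\omega\in\Lambda$. For a point $S=(\wp(z),\wp'(z))$ we put
\[
Z(S)=\zeta(z)-\eta(z),
\]
and we set $Z(0)=0$. This is a well-defined odd function on $E(\C)$. If $S,S',S+S'$ are non-zero, the addition formula for $\zeta$ gives
\begin{equation}\label{E.add}
Z(S+S')-Z(S)-Z(S')=\tfrac12\,{\rm sl}(S,S'),
\end{equation}
where ${\rm sl}$ is the slope of the chord (or tangent) through the two points. If $S$ has order $N\ge2$, summation gives
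\begin{equation}\label{E.tors}
Z(S)=-\frac1{2N}\sum_{k=1}^{N-2}{\rm sl}(kS,S).
\end{equation}
Finally, if an isogeny $\varphi:E\to E'$ is induced by $z\mapsto\mu z$, then
\begin{equation}\label{E.isog}
Z_{E'}(\varphi S)=\mu^{-1}\sum_{T\in\ker\varphi}Z_E(S+T).
\end{equation}
In fact the difference of the two sides has no poles, is periodic and harmonic, hence constant, and it is odd.

The next lemma is a form of the classical expression of the lengths by elliptic integrals (see e.g. \cite{Sie}).

\begin{lem}\label{L.length}
If a trajectory with caustic $C_\lambda$ closes after $n$ bounces, then $2nP=0$ and its length is $\pm2nZ(P)$. If $P$ has order $N$, the period of the family divides $2N$.
\end{lem}

\begin{proof}
Let $t_1\le u\le t_2\le1$ be the parameters of the two confocal conics through the moving point; the table is given by $t_1\ge0$. Choose the time $s$ so that the speed is $t_2-t_1$. Jacobi's equations for a line tangent to $C_\lambda$ (see e.g. \cite{DR}) read
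\[
(\d t_i/\d s)^2=4(1-t_i)(u-t_i)(\lambda-t_i),\qquad i=1,2 .
\]
So along each chord $\sigma-t_i$ is a translate of $\wp(s)$. A bounce reverses $\d t_1/\d s$ and preserves $\d t_2/\d s$.

The lattice $\Lambda$ is rectangular. Let $\omega$ be its least positive element, and let $z\in(0,\omega/2)$ satisfy $\wp(z)=\sigma$. Along the whole trajectory $\sigma-t_2$ is a single bounded translate $\wp(s+s_0)$, of least period $\omega$. On each chord $\sigma-t_1$ runs through the values of $\wp$ on $[z,\omega-z]$. If the trajectory closes after $n$ bounces, then $n(\omega-2z)=m\omega$ for an integer $m$. Hence $2nz=(n-m)\omega$, and the length is
\[
n\int_z^{\omega-z}\wp(s)\,\d s-\int_0^{m\omega}\wp(s+s_0)\,\d s
=n\bigl(2\zeta(z)-\eta(\omega)\bigr)+m\eta(\omega)=2n\bigl(\zeta(z)-\eta(z)\bigr).
\]
After $N$ bounces the elapsed time is a multiple of $\omega$, so the $t_i$ and their derivatives resume their initial values. If we start off the axes, position and velocity then return up to a symmetry $(x,y)\mapsto(\pm x,\pm y)$. They return exactly after $2N$ bounces.
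\end{proof}

\subsection{Relations}\label{SS.rel}
Let $u\neq0,1$. We say that $\lambda\ne0,1,u$ is a {\it proper value} for $u$ if $P$ is torsion. We then write $N(\lambda)$ for the order of $P$ and put $\kappa(\lambda)=Z(P)^2$. We add two {\it improper values}, both of order $N=2$: the {\it major axis} $\lambda=u$, with $\kappa=1$, and the {\it minor axis} $\lambda=1$, with $\kappa=u$. In all cases a closed trajectory with $n$ bounces has squared length $4n^2\kappa$.

By a {\it relation} we mean an equality
\begin{equation}\label{E.rel}
n_1^2\,\kappa(\lambda_1)=n_2^2\,\kappa(\lambda_2),
\end{equation}
where $\lambda_1\ne\lambda_2$ are values for the same $u$, proper or not, and $n_i$ is a positive multiple of $N_i=N(\lambda_i)$. Two families with commensurable lengths give a relation. By Lemma \ref{L.length}, a resonance between families of periods $p_1,p_2$ gives a relation with
\begin{equation}\label{E.res}
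n_i=2p_i,\qquad N_i\le n_i\le 4N_i .
\end{equation}

By \eqref{E.tors}, $\kappa(\lambda)$ is given by a rational expression in $u,\lambda$ over $\Q$ which depends only on $N(\lambda)$. So relations make sense in any field of characteristic zero, and they are preserved by Galois conjugation.

\smallskip

{\tt Exchanging the axes}. The substitution $(u,\lambda)\mapsto(1/u,\lambda/u)$ rescales $E$ and exchanges $T_1,T_2$. It preserves the orders, divides every $\kappa$ by $u$, and exchanges the two axes. Hence, unless both values in a relation are improper, we may assume that neither is the minor axis.

\subsection{Tate's parametrisation}\label{SS.tate}
Let $\Omega$ be $\C$, or an algebraic closure of $\Q_p$ or of a field of complex Laurent series, with its usual absolute value. Let $\lambda\in\Omega$ be a proper value for $u\in\Omega$, and let $\nu$ be a positive multiple of $2N(\lambda)$. We put
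\[
\varepsilon=\log\nu\quad\hbox{if }\Omega=\C,\qquad\qquad \varepsilon=-\log|\nu|\quad\hbox{otherwise}.
\]
If $\Omega=\C$ or $|j|>1$, we have $E(\Omega)\cong\Omega^*/q^\Z$ with $|q|<1$. Over $\C$ we take $q=e^{2\pi i\tau}$ with $\tau$ in the standard fundamental domain. After a change of sign, $P$ is the class of an element $w$ with
\[
|w|=|q|^\theta,\qquad 0\le\theta\le\tfrac12,\qquad N(\lambda)\,\theta\in\Z .
\]
We put $\ell=-\log|q|$, and we say that $E$ has {\it type $i$} if $T_i$ is the class of $-1$. In the remaining case, that of good reduction, we put $\ell=\theta=0$. Note that $\ell=\log^+|j|$, up to a bounded error when $\Omega=\C$.

Let $\psi$ be the N\'eron function of $E$, normalised as in \cite[Ch. VI]{Sil2}. Let $B$ be the function of period $1$ equal to $x^2-x+1/6$ on $[0,1]$. For a non-zero point $S\in E[\nu]$, represented by $w'$ with $|w'|=|q|^{\theta'}$, we have
\begin{equation}\label{E.neron}
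2\psi(S)=B(\theta')\,\ell+O(\varepsilon).
\end{equation}
To see this, take $0\le\theta'\le1/2$. By \cite[VI.3.4, VI.4.2]{Sil2} the error is $-2\log|1-w'|$, plus a bounded term over $\C$. Now either $\theta'\ge1/\nu$, or $w'\neq1$ is a $\nu$-th root of unity, and in both cases the error is $O(\varepsilon)$. For good reduction \eqref{E.neron} means that $\psi(S)=O(\varepsilon)$. This follows from \cite[VI.4.1]{Sil2} and the bound \cite[IV.6.1]{Sil1} for torsion in formal groups.

\begin{lem}\label{L.trop}
Up to errors $O(\varepsilon)$, we have $\log|u|=-\theta\ell$ in type $1$, $\log|u|=\theta\ell$ in type $2$, and $\log|u|=0$ in type $3$ and for good reduction. In type $3$ we also have $\log|u-1|=-(\frac12-\theta)\ell+O(\varepsilon)$.
\end{lem}

\begin{proof}
By the quasi-parallelogram law, $\log|X(S)-X(S')|$ equals $2\psi(S)+2\psi(S')-\psi(S+S')-\psi(S-S')$ plus a constant depending only on $E$. So \eqref{E.diff} gives
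\begin{align*}
\log|u|&=2\psi(T_2)-2\psi(P+T_2)-2\psi(T_1)+2\psi(P+T_1),\\
\log|u-1|&=2\psi(T_2)-2\psi(T_3)-2\psi(P)+2\psi(P+T_1).
\end{align*}
One of the $T_i$ has $\theta'=0$ and the other two have $\theta'=1/2$. It now suffices to insert \eqref{E.neron}, using $B(\theta+\frac12)=\theta^2-\frac1{12}$.
\end{proof}

In type $1$ we shall need finer information. The point $T_2$ is then the class of a square root $Q$ of $q$. We put $t=Q/w$, so that $|t|=|q|^{1/2-\theta}\le1$. The pair $(w,t)$ determines $\lambda$, by \eqref{E.diff}.

\begin{lem}\label{L.series}
There are series $U_1,Y_1,Y_2\in\Z[t][[w]]$, which over $\C$ are holomorphic and bounded for $|w|<c_0$, $|t|<2$ (for some $c_0>0$), with the following property. Suppose that $E$ has type $1$ and $|w|<1$, and that $|w|<c_0$ if $\Omega=\C$. Then
\[
u=4w\bigl((1-t)^2+wU_1\bigr),
\]
and $\kappa(\lambda)=y^2$, where
\[
y=1-2\theta+4w\bigl(\theta-(1-\theta)t^2\bigr)+w^2(Y_1+\theta Y_2).
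\]
\end{lem}

\begin{proof}
For a suitable $a\in\Omega^*$ we have $X=a^2X_q+{\rm const}$ and, on non-zero torsion points, $Z=aZ_q$, where
\begin{equation}\label{E.q}
\begin{aligned}
X_q(w)&=\sum_{n\in\Z}\frac{q^nw}{(1-q^nw)^2},\\
Z_q(w)&=\frac{\log|w|}{\log|q|}-\frac12-\sum_{n\ge0}\frac{q^nw}{1-q^nw}+\sum_{n\ge1}\frac{q^n/w}{1-q^n/w}.
\end{aligned}
\end{equation}
Over $\C$ these are the classical expansions, valid at all points. For the other fields the first one is Tate's \cite[V.3]{Sil2}. As to the second, $aZ_q$ is $q$-periodic and odd, and it satisfies \eqref{E.add}: the logarithmic terms cancel there, and what remains is an identity of series. So it agrees with \eqref{E.tors} on torsion points.

We substitute $Q=wt$ and $q=w^2t^2$. Writing dots for elements of $w^2\Z[t][[w]]$, we find
\begin{gather*}
X_q(w)-X_q(-1)=\tfrac14+A,\qquad A=w(1+t^2)+\cdots,\\
X_q(w)-X_q(Q)=w(1-t)^2+\cdots,\qquad -2Z_q(w)=1-2\theta+2w(1-t^2)+\cdots .
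\end{gather*}
By \eqref{E.diff} we have $a^2=4/(1+4A)$, which gives the formula for $u$. We take $y=-2Z_q(w)(1+4A)^{-1/2}$, and we recall that $(1+4A)^{-1/2}=1-2A+6A^2-\ldots$ lies in $\Z[[A]]$.
\end{proof}

\subsection{Auxiliary results}
We shall use three known theorems. The first, due to S. David, bounds the order of a torsion point.

\begin{thm}[{\cite[Th\'eor\`eme 1.2]{D}}]\label{T.David}
If an elliptic curve with invariant $j$ and a point of order $N$ on it are defined over a number field of degree $D$, then $N\ll D\,(1+h(j)+\log D)$.
\end{thm}

The second is a version, due to P. Habegger and J. Pila, of the Pila--Wilkie counting theorem. {\it Definable} refers to the structure $\R_{\rm an,exp}$.

\begin{thm}[{\cite[Corollary 7.2]{HP}}]\label{T.HP}
Let $(\mathcal Z_r)$ be a definable family of subsets of $\R^a\times\R^b$, with projections $\pi_1,\pi_2$, and let $\gamma>0$. There is a constant $C$, independent of $r$, with the following property. Let $N\geq 1$, and let $\Sigma\subset\mathcal Z_r$ be such that $\pi_1(\Sigma)$ consists of rational points of multiplicative height at most $N$, while $\#\pi_2(\Sigma)>CN^\gamma$. Then $\mathcal Z_r$ contains a definable real-analytic arc on which $\pi_1$ is semialgebraic and $\pi_2$ is not constant.
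\end{thm}

The third is the Ax--Schanuel theorem for periods of B. Bakker and J. Tsimerman (see also \cite{BCFN}). We state the case of one variable.

\begin{thm}[{\cite[Theorem 1.3]{BT}}]\label{T.BT}
Consider an admissible graded-polarisable variation of integral mixed Hodge structures on a smooth complex variety $V$, with algebraic monodromy group $G$. Restrict its periods, and the rational functions on $V$, to a non-constant germ of holomorphic curve which is Zariski dense in $V$. The field so generated has transcendence degree at least $\dim G+1$ over $\C$.
\end{thm}

This transcendence degree is also at most $\dim G+\dim V$, which is the dimension of the period torsor of \cite{BT}.

\section{Proofs}

The three theorems rest on the following propositions about the relations \eqref{E.rel}. An index $i$ on $E,P,j,\theta,\ldots$ refers to the value $\lambda_i$.

\begin{prop}\label{P.trans}
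If $u$ is transcendental, there is no relation.
\end{prop}

\begin{prop}\label{P.height}
Let $u$ be algebraic and let $\lambda_1$ be a value of order $N_1>5000$.
\begin{enumerate}
\item[(i)] We have $h(j_1)\ll h(u)+\log N_1$.
\item[(ii)] If a relation \eqref{E.rel} holds, then $h(u)\ll D^3(\log\nu)^4$, where $D=[\Q(u,\lambda_1,\lambda_2):\Q]$ and $\nu=2n_1n_2$.
\end{enumerate}
\end{prop}

\begin{prop}\label{P.count}
Let $u$ be algebraic and $\gamma>0$, and let $N$ denote the largest order of the values involved.
\begin{enumerate}
\item[(i)] If $\lambda_1,\lambda_2$ satisfy a relation, then $[\Q(u,\lambda_1,\lambda_2):\Q(u)]\ll_\gamma N^\gamma$.
\item[(ii)] If two distinct unordered pairs of values for $u$ satisfy relations, then $u$ and these three or four values generate a field of degree $\ll_\gamma N^\gamma$ over $\Q$.
\end{enumerate}
The constants depend neither on $u$ nor on the coefficients of the relations.
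\end{prop}

We first deduce the theorems, and then prove the propositions in turn.

\subsection{Proof of Theorems \ref{T.one}, \ref{T.degree} and \ref{T.comm}}
For given $n_1,n_2$, the complex numbers $u$ which admit a relation \eqref{E.rel} form a constructible set. By Proposition \ref{P.trans} it contains no transcendental number, so it is finite. For each $u$ there are finitely many values of a given order. Hence {\it the resonances of bounded period, in all ellipses together, are finite in number}.

Consider a resonance, with $N=N_1\ge N_2$ and $D=[\Q(u,\lambda_1,\lambda_2):\Q]$. By \eqref{E.res} its period is at most $2N$, and $\nu\le32N^2$. The curve $E_1$ and the point $P_1$ are defined over a field of degree at most $2D$. If $N>5000$, Theorem \ref{T.David} and Proposition \ref{P.height} give $N\ll D^4(\log N)^4$. So in all cases
\begin{equation}\label{E.orbit}
D\gg N^{1/4}/\log N .
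\end{equation}

Proposition \ref{P.count}(i) with $\gamma=1/40$ now gives $[\Q(u):\Q]\gg N^{1/5}$. In particular a bound for this degree bounds the period. This proves Theorem \ref{T.degree}.

Suppose that an ellipse has two distinct resonances, and let $N$ be the largest order which occurs in them. We apply \eqref{E.orbit} to a resonance in which $N$ occurs, and compare with Proposition \ref{P.count}(ii) for $\gamma=1/5$. It follows that $N$ is bounded by an absolute constant. So in an ellipse with more than one resonance all resonances have bounded period. This proves Theorem \ref{T.one}.

In Theorem \ref{T.comm}, the transcendental case is Proposition \ref{P.trans}. Let $u$ be algebraic and consider any relation with $N=N_1\ge N_2$ and $N>5000$. By Proposition \ref{P.count}(i) we have $D\ll_uN^{1/2}$, and by Proposition \ref{P.height}(i) we have $h(j_1)\ll_u\log N$. Theorem \ref{T.David} gives $N\ll_uN^{1/2}\log N$. Hence $N$ is bounded in terms of $u$, and only finitely many pairs of values occur. \qed

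\subsection{A local lemma}
We consider a relation \eqref{E.rel} in one of the fields $\Omega$ of \S\ref{SS.tate}, and we take $\nu=2n_1n_2$. We assume that $\lambda_1$ is proper with $0<\theta_1<1/2$, and that $\lambda_2$ is either proper or the major axis. In the latter case we put $\theta_2=0$. Define the non-negative integers
\[
k_i=n_i\theta_i,\qquad m_i=n_i-2k_i ,
\]
and put
\[
R=\begin{cases} m_1^2-m_2^2&\hbox{if } m_1\ne m_2,\\ m_1(k_1-k_2)&\hbox{if } m_1=m_2,\ k_1\ne k_2,\\ m_1k_1&\hbox{if } m_1=m_2,\ k_1=k_2.\end{cases}
\]
This is a non-zero integer between $-\nu^2$ and $\nu^2$. It depends only on $n_1,n_2,\theta_1,\theta_2$.

\begin{lem}\label{L.local}
Let $0<\delta\le1/4$. Suppose that $\theta_1\le\frac12-\delta$, and that either $\theta_2\le\frac12-\delta$ or $\theta_2=\frac12$. Then
\[
\log^+|1/u|\ll_\delta\ \varepsilon+\log^+|1/R| .
\]
\end{lem}

\begin{proof}
Put $g=\log^+|1/u|$ and $\varepsilon'=\varepsilon+\log^+|1/R|$. Suppose that $g>C\varepsilon'$, where $C$ is large in terms of $\delta$, and put $\rho=e^{-\delta g}$. We write $O^*(x)$ for a quantity of absolute value at most $e^{O(\varepsilon')}|x|$. The integers $n_i,k_i,m_i$ are $O^*(1)$, and so are the inverses of the divisors of $4R$. By the choice of $C$, an equality $1=O^*(\rho)$ is impossible.

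By Lemma \ref{L.trop}, each proper $\lambda_i$ has type $1$, and $\log|1/w_i|=\theta_i\ell_i=g+O(\varepsilon)$. In particular $|w_i|\le e^{-g/2}\le\rho$, and Lemma \ref{L.series} applies. For the major axis we put $y_2=1$. The relation becomes $n_1y_1=\pm n_2y_2$.

\smallskip

{\it The constant terms}. We have $n_iy_i=m_i+O^*(\rho)$. Hence $m_1^2-m_2^2=O^*(\rho)$, and the definition of $R$ forces $m_1=m_2$. Call this integer $m$; it is positive and divides $R$. The minus sign would give $2m=O^*(\rho)$, so $n_1y_1=n_2y_2$.

Since $m>0$, we have $\theta_2\neq1/2$. So for each proper $\lambda_i$
\[
\log|1/t_i|=(\tfrac12-\theta_i)\ell_i\ge\delta\ell_i\ge2\delta\,\theta_i\ell_i\ge\delta g,
\]
that is, $|t_i|\le\rho$.

\smallskip

{\it The terms of order $u$}. For a proper $\lambda_i$, Lemma \ref{L.series} gives
\begin{equation}\label{E.W}
\frac{n_iy_i-m}{u}=k_i+2k_it_i+t_i^2\,W'(w_i,t_i)+w_i\,W''(w_i,t_i).
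\end{equation}
Here $W',W''$ are linear combinations, with coefficients $n_i$ and $k_i$, of fixed series in $\frac14\Z[[w,t]]$ which converge near the origin over $\C$. So on the polydisc of radius $\rho$ they are $O^*(1)$ and have Lipschitz constants $O^*(1)$. For the major axis the left side of \eqref{E.W} is $0=k_2$.

The left side is the same for $i=1,2$. Hence $k_1-k_2=O^*(\rho)$, and the definition of $R$ forces $k_1=k_2$. Call this integer $k$; it is positive and divides $R$. It follows that $\lambda_2$ is proper and that $n_1=n_2$. So the series $W',W''$ are the same for the two indices.

\smallskip

{\it Conclusion}. Let $\Delta=\max(|w_1-w_2|,|t_1-t_2|)$. With $U=(1-t)^2+wU_1$, the two expressions for $u$ give
\[
(w_1-w_2)\,U(w_1,t_1)=w_2\bigl(U(w_2,t_2)-U(w_1,t_1)\bigr).
\]
As $U(w_1,t_1)=1+O^*(\rho)$, we get $w_1-w_2=O^*(\rho\Delta)$. Subtracting the two equations \eqref{E.W} then gives $2k(t_1-t_2)=O^*(\rho\Delta)$. Thus $\Delta=O^*(\rho\Delta)$, whence $\Delta=0$. But then $\lambda_1=\lambda_2$, a contradiction.
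\end{proof}

\subsection{Proof of Proposition \ref{P.trans}}
Suppose that a relation holds with $u$ transcendental. It then holds identically on the locus of $(u,\lambda_1,\lambda_2)$ over $\overline\Q$, which is a curve. So we may regard $u$ as a complex variable and $\lambda_1,\lambda_2$ as algebraic functions of it.

The two values cannot both be axes, because $u$ is not constant. So we may assume that neither is the minor axis. The duplication formula shows that $2P=T_1$ holds for a single value, $\lambda=u/(u-1)$. For this value \eqref{E.add} gives $\kappa=u^2/(4(u-1))$, which is not constant, so it has no relation with the major axis. We may therefore assume that $\lambda_1$ is proper and $2P_1\ne T_1$.

Near a general point of the curve, choose a basis $\omega_1,\omega_2$ of $\Lambda_1$ such that $\omega_1/2,\omega_2/2$ give $T_1,T_2$ and $\tau=\omega_2/\omega_1$ lies in the upper half-plane. The point $P_1$ corresponds to $\alpha\omega_1+\theta\omega_2$, with constant rationals $\alpha,\theta$. Replacing $\omega_1$ by $\omega_1+2\omega_2$ changes $\theta$ into $\theta-2\alpha$. Since $2P_1\ne0,T_1$, one of these two bases has $2\theta\notin\Z$. After a translation and a change of sign we obtain $0<\theta<1/2$.

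By \eqref{E.diff} and \eqref{E.q}, with $q=e^{2\pi i\tau}$ and $w=e^{2\pi i\alpha}q^\theta$, the functions $u,\lambda_1$ are convergent Puiseux series in $q$. Here $\tau$ is not constant, because $u$ is not. So these series define an embedding of $\C(u,\lambda_1)$ in the algebraic closure $\Omega$ of $\C((q))$, which we extend to $\lambda_2$. In $\Omega$ the curve $E_1$ has type $1$, with $\theta_1=\theta$ and $|u|=|w|<1$. On the other hand $\varepsilon=0$ and $|R|=1$. This contradicts Lemma \ref{L.local}, applied with a small enough $\delta$. \qed

\subsection{Proof of Proposition \ref{P.height}}
Let $K$ be the number field generated by $u$ and the values under consideration. We normalise each place $v$ of $K$ to extend a usual absolute value of $\Q$, and give it the weight $d_v=[K_v:\Q_v]/[K:\Q]$. The quantities of \S\ref{SS.tate} now carry an index $v$. We have $\sum d_v\varepsilon_v=2\log\nu$.

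\smallskip

{\tt The distribution of the $\theta_v$}. Let $\lambda$ be a proper value of order $N$, and put $H=\sum d_v\ell_v=h(j)+O(1)$. Let $M\geq 1$ be an integer with $2M<N$, and put $\delta=1/(4M+4)$. We claim that
\begin{equation}\label{E.fejer}
\sum_{\theta_v\notin[\delta,\frac12-\delta]}d_v\ell_v\le17\,\delta H+O(\log\nu).
\end{equation}
We use Fourier averaging, as in the work of M. Hindry and J. Silverman \cite{HS}. For $1\le m\le M$ the point $2mP$ is non-zero and torsion, so $\sum d_v\psi_v(2mP)=0$. By \eqref{E.neron},
\begin{equation}\label{E.B}
\sum_v d_v\ell_v\,B(2m\theta_v)=O(\log\nu).
\end{equation}
The Fej\'er kernel $\Phi(x)=1+2\sum_{m=1}^M(1-\frac m{M+1})\cos2\pi mx$ is non-negative, and it is at least $1/(\pi^2\delta)$ when $x$ is within $2\delta$ of an integer. From $B(x)=\pi^{-2}\sum_{k\ge1}k^{-2}\cos2\pi kx$ we get
\[
2\sum_{m=1}^M\Bigl(1-\frac m{M+1}\Bigr)B(mx)=\frac1{\pi^2}\sum_{k\ge1}\frac{\Phi(kx)-1}{k^2}\ \ge\ \frac{\Phi(x)}{\pi^2}-\frac16 .
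\]
We put $x=2\theta_v$, multiply by $d_v\ell_v$, sum over $v$ and use \eqref{E.B}. Since $\pi^4/6<17$, this gives \eqref{E.fejer}.

\smallskip

{\tt Proof of (i)}. Take $\delta=1/40$ in \eqref{E.fejer}. The places with $\theta_v\in[\delta,\frac12-\delta]$ contribute at least $H/2-O(\log\nu)$ to $H$. At each of them, whatever the type, Lemma \ref{L.trop} gives
\[
\log^+|u|_v+\log^+|1/u|_v+\log^+|1/(u-1)|_v\ge\ell_v/40-O(\varepsilon_v).
\]
The weighted sum of the left side over all places is $3h(u)+O(1)$. Hence, for every value of order greater than $5000$,
\begin{equation}\label{E.H}
H\le240\,h(u)+O(\log\nu).
\end{equation}
Taking $\nu=2N_1$ proves (i).

\smallskip

{\tt Proof of (ii)}. Now $\nu=2n_1n_2$ and $[K:\Q]=D$. Exchanging the axes changes neither $K$ nor $h(u)$, so we may assume that $\lambda_2$ is not the minor axis. Put $g_v=\log^+|1/u|_v$, so that $h(u)=\sum d_vg_v$. We fix $\delta=10^{-4}$, that is, $M=2499$.

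Call a place {\it central} if $\theta_{i,v}\in[\delta,\frac12-\delta]$ for each $i$ with $N_i>5000$. By Lemma \ref{L.trop}, $g_v\le\ell_{i,v}/2+O(\varepsilon_v)$ for each proper $\lambda_i$. So by \eqref{E.fejer} and \eqref{E.H} the other places contribute at most $17\cdot240\,\delta\,h(u)+O(\log\nu)$ to $h(u)$. As $17\cdot240\,\delta<1/2$, we obtain
\begin{equation}\label{E.central}
h(u)\le2\sum_{v\ {\rm central}}d_vg_v+O(\log\nu).
\end{equation}
If $N_2\le5000$, then $\theta_{2,v}$ is a multiple of $1/N_2$. So in every case, at a central place,
\begin{equation}\label{E.range}
\theta_{1,v}\in[\delta,\tfrac12-\delta],\qquad \theta_{2,v}\in[\delta,\tfrac12-\delta]\cup\{0,\tfrac12\}.
\end{equation}
Lemma \ref{L.local} therefore applies. It gives a non-zero integer $R_v$, between $-\nu^2$ and $\nu^2$, with
\begin{equation}\label{E.g}
g_v\ll\varepsilon_v+\log^+|1/R_v|_v .
\end{equation}
In particular $g_v\ll\log\nu$. There are $O(\log\nu)$ primes dividing $\nu$. Hence the central places which are archimedean or divide $\nu$ contribute $O((\log\nu)^2)$ to \eqref{E.central}.

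Let $v$ be any other central place with $g_v>0$. Then $\varepsilon_v=0$, so Lemma \ref{L.trop} holds with no error. For each proper $\lambda_i$ it gives $g_v=\theta_{i,v}\ell_{i,v}$, that is,
\[
\theta_{i,v}=\frac{{\rm ord}_v(u)}{{\rm ord}_v(1/j_i)},
\]
where ${\rm ord}_v$ is the valuation of $K$ with value group $\Z$. By \eqref{E.g} the numerator is $\ll{\rm ord}_v(R_v)\ll D\log\nu$. By \eqref{E.range} we have $\theta_{i,v}\ge\delta$, so the denominator is also $\ll D\log\nu$.

Thus the pair $(\theta_{1,v},\theta_{2,v})$ is determined by at most three positive integers of size $O(D\log\nu)$. Since $n_1,n_2$ do not depend on $v$, the integer $R_v$ takes only $O((D\log\nu)^3)$ values at these places. For each such value $R$ we have $\sum_vd_v\log^+|1/R|_v=h(R)\le2\log\nu$. By \eqref{E.g} these places contribute $O(D^3(\log\nu)^4)$ to \eqref{E.central}, which proves (ii). \qed

\subsection{Proof of Proposition \ref{P.count}}
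Let $\lambda_1,\ldots,\lambda_s$ be the distinct values involved, so $s=2$ in case (i) and $s=3$ or $4$ in case (ii). Put $Z_i=Z(P_i)$ for a proper value, and $Z_i=1$ or $\sqrt u$ for the major or minor axis. The relations have the shape $Z_i^2=r^2Z_{i'}^2$ with $r\in\Q^*$. There are finitely many possibilities for the pairs $\{i,i'\}$ and for the indices which correspond to axes, and we fix one of them.

\subsubsection{Reduction to an arc}
Consider the tuples of complex numbers $u\ne0,1$ and distinct $\lambda_1,\ldots,\lambda_s$, where $\lambda_i=u$ or $1$ for an axis and $\lambda_i\neq0,1,u$ otherwise. For each index of the second kind we adjoin {\it Betti coordinates} $\alpha_i,\beta_i\in[0,1)$. By this we mean that $P_i$ has the logarithm
\[
z_i=\alpha_i\omega_{i1}+\beta_i\omega_{i2}
\]
for some basis of $\Lambda_i$ whose ratio lies in the standard fundamental domain. We impose the equations $Z_i^2=r^2Z_{i'}^2$, but we do not require $P_i$ to be torsion.

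We regard the numbers $r$, and in case (i) also $u$, as parameters. The resulting family of sets is definable. Indeed, for $|q|\le|w|\le1$ and $|q|\le e^{-\pi\sqrt3}$, each sum in \eqref{E.q} is a rational function plus a restricted analytic function of $w$ and $q/w$.

Each conjugate of the given tuple, over $\Q(u)$ in case (i) and over $\Q$ in case (ii), gives a point of one and the same set of the family. Its Betti coordinates are rationals of height at most $N$. By Theorem \ref{T.HP}, it suffices to show that there is no real-analytic arc along which the following hold:
\begin{itemize}
\item $u,\lambda_1,\ldots,\lambda_s$ are not all constant, and in case (i) $u$ is constant;
\item the $\lambda_i$ are distinct, and the given equations $Z_i=\pm rZ_{i'}$ are satisfied;
\item the $\alpha_i,\beta_i$ generate a field of transcendence degree at most $1$ over $\C$.
\end{itemize}

Suppose that such an arc exists. We shrink it freely, and by definable choice we may assume that the bases $\omega_{i1},\omega_{i2}$ vary analytically. We regard all our functions as holomorphic germs in the complexified parameter. Let $F=\C(u,\lambda_1,\ldots,\lambda_s)$, with algebraic closure $\overline F$, and put
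\[
d={\rm tr.deg}_\C\,F\ge1,\qquad e={\rm tr.deg}_F\,F(Z_1,\ldots,Z_s).
\]

\subsubsection{Dependent points}
If $j_i$ is constant, then $E_i$ is isomorphic over $\overline F$ to a curve over $\C$, and we call {\it constant} the points which come from complex points. If $j_i$ is not constant, only $0$ is called constant. By \eqref{E.add}, \eqref{E.tors} and \eqref{E.isog}, the function $Z$ is additive modulo $\overline F$ on $E_i(\overline F)$, it sends torsion points and constant points into $\overline F$, and an isogeny $\varphi$ with multiplier $\mu\in\overline F$ satisfies
\begin{equation}\label{E.mod}
Z(\varphi S)\equiv\frac{\deg\varphi}{\mu}\,Z(S)\pmod{\overline F}.
\end{equation}

Let $I$ be the set of indices, not corresponding to axes, for which no positive multiple of $P_i$ is constant. If $i\notin I$, then $\lambda_i$ is an axis, or $P_i$ is identically torsion, or both $u$ and $\lambda_i$ are constant. In each case $\lambda_i$ is algebraic over $\C(u)$ and $Z_i\in\overline F$.

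We call a subset $J\subset I$ {\it dependent} if for some $i\in J$ there is an equality
\begin{equation}\label{E.dep}
kP_i=\sum_{i'\in J,\ i'\ne i}\varphi_{i'}(P_{i'})+P_0,
\end{equation}
with an integer $k\ge1$, homomorphisms $\varphi_{i'}:E_{i'}\to E_i$ and a constant point $P_0$. Within each isogeny class this is linear dependence over the field of endomorphisms. So all maximal independent subsets of $I$ have the same cardinality, which we denote by $b$.

\begin{lem}\label{L.pair}
Suppose that $\{1,2\}\subset I$ is dependent, and let $c_1$ be the parameter of $E_1$ in \eqref{E.leg}.
\begin{enumerate}
\item[(a)] The function $u$ is algebraic over $\C(c_1)$.
\item[(b)] If $Z_2=rZ_1$ with $r\in\Q^*$, then $Z_1\in\overline F$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $kP_2=\varphi(P_1)+P_0$ for an isogeny $\varphi$. Also $c_1\ne c_2$, because $\lambda_1\neq\lambda_2$. As in \cite{CZ}, we shall compare fields of definition in (a) and poles of $j$-invariants in (b).

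(a) On the models \eqref{E.leg}, both curves, $\varphi$ and $P_0$ are defined over the algebraic closure $F_0$ of $\C(c_1)$. Suppose that $x=1/(1-u)$ is transcendental over $F_0$. The fields of definition of $P_1$ and $P_2$ over $F_0(x)$ are generated by $\sqrt{x(x-1)(x-c_i)}$, so they are distinct quadratic extensions. Hence some automorphism over $F_0(x)$ fixes $P_1$ and sends $P_2$ to $-P_2$. This gives $2kP_2=0$, contrary to $2\in I$.

(b) If $c_1$ were constant, then by (a) so would be $u$ and $\lambda_1$, contrary to $1\in I$. So $j_1,j_2$ are not constant and $P_0=0$. Suppose that $Z_1\notin\overline F$. Then \eqref{E.mod} gives $\mu=\deg\varphi/(kr)\in\Q$. Thus $\Lambda_1,\Lambda_2$ are commensurable, and so are the period lattices $\sqrt{1-u}\,\Lambda_i$ of the two Legendre curves.

By the Picard--Fuchs equation, the Wronskian $\omega_1\d\omega_2-\omega_2\d\omega_1$ of an oriented basis of Legendre periods is a universal non-zero constant times $\d c/(c(c-1))=\d f/f$, where $f=(c-1)/c$. Commensurable lattices have Wronskians in a positive rational ratio. Hence $f_1=A\xi^{a_1}$ and $f_2=\xi^{a_2}$, for a non-constant function $\xi$, a constant $A\neq0$ and coprime positive integers $a_1,a_2$.

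Since the curves are isogenous, each of $j_1,j_2$ is integral over the ring generated by the other. So they have the same poles as rational functions of $\xi$. The poles of $j_i$ in $\C^*$ are the solutions of $f_i=1$. This forces $a_1=a_2=1$ and $A=1$. Thus $c_1=c_2$, a contradiction.
\end{proof}

\begin{lem}\label{L.AS}
We have $2b\le d+e$.
\end{lem}

\begin{proof}
We may assume $b\ge1$. Let $V$ be a smooth model, of dimension $d$, of a finite extension of $F$ over which the $P_i$ and all homomorphisms between the $E_i$ are defined. On $V$ consider the variation $\bigoplus_{i\in I}H^1(E_i,\{0,P_i\})$, with monodromy group $G$, and its pure quotient $\bigoplus_{i\in I}H^1(E_i)$, with monodromy group $G_0$.

We recall why $\dim G\ge\dim G_0+2b$. By Andr\'e's normality theorem \cite[Theorem 1]{An}, the kernel of $G\to G_0$ is a subvariation of Hodge structures of $\bigoplus H_1(E_i,\Q)$. So it is the first homology of an abelian subscheme $\mathcal B$ of $\prod E_i$. Modulo $\mathcal B$ the extension of local systems defined by $(P_i)$ splits, because $G_0$ is semisimple. By Manin's theorem of the kernel (see \cite{An}), a positive multiple of $(P_i)$ is then constant modulo $\mathcal B$. Therefore $\mathcal B$ surjects onto $\prod_{i\in J}E_i$ for each independent $J$, and $\dim\mathcal B\ge b$.

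The periods of the pure quotient are the $\omega_{ik}$ and $\eta(\omega_{ik})$. Together with $F$ they generate a field of transcendence degree at most $d+\dim G_0$. Up to algebraic functions, the remaining periods are
\[
z_i=\alpha_i\omega_{i1}+\beta_i\omega_{i2},\qquad \zeta(z_i)=Z_i+\alpha_i\eta(\omega_{i1})+\beta_i\eta(\omega_{i2}).
\]
They increase the transcendence degree by at most $1+e$. So Theorem \ref{T.BT} gives
\[
\dim G_0+2b+1\le d+\dim G_0+1+e. \qedhere
\]
\end{proof}

\subsubsection{End of the proof}
Let $J$ be any maximal independent subset of $I$. Each $i\in I\setminus J$ satisfies an equality \eqref{E.dep} with a sum over $J$, in which some $\varphi_{i'}$ is non-zero. So $E_i$ is isogenous to $E_{i'}$, and $\lambda_i$ is algebraic over $\C(u,\lambda_{i'})$. Hence $F$ is algebraic over the field generated by $u$ and the $\lambda_i$, $i\in J$, and $d\le b+1$. Similarly, by \eqref{E.mod} every $Z_i$ is algebraic over the field generated by $F$ and the $Z_i$, $i\in J$. So $e\le b$. We distinguish two cases.

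\smallskip

{\it Case 1: $d\le b$}. Then $I$ is not empty, and Lemma \ref{L.AS} gives $e=b$. So the $Z_i$ indexed by any independent set are algebraically independent over $F$. Take $i\in I$; in particular $Z_i\notin\overline F$. This index occurs in one of our equations $Z_i=\pm rZ_{i'}$. Then $Z_{i'}\notin\overline F$, so $i'\in I$, and the pair $\{i,i'\}$ must be dependent. This contradicts Lemma \ref{L.pair}(b).

\smallskip

{\it Case 2: $d=b+1$}. Then $u$ and the $c_i$, $i\in J$, are algebraically independent. In particular $u$ is not constant, so we are in case (ii). The $E_i$, $i\in J$, are pairwise non-isogenous. Hence an index in $I\setminus J$ would form a dependent pair with a single index of $J$, which contradicts Lemma \ref{L.pair}(a). So $I=J$, and Lemma \ref{L.AS} gives $e\ge\#I-1$.

On the other hand, the two equations divide the $s$ indices into $s-2$ classes, within which the $Z_i$ are non-zero rational multiples of each other. No class contains two indices outside $I$. Otherwise, at a point of the arc where $u$ is transcendental, we would obtain a relation, against Proposition \ref{P.trans}. So $s-\#I$ of the classes contain an index outside $I$, and their $Z_i$ lie in $\overline F$. Therefore $e\le(s-2)-(s-\#I)=\#I-2$, a contradiction.

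\smallskip

Thus the arc does not exist, and the proposition is proved. \qed

\section{Final remarks}\label{S.final}

{\tt Iterated trajectories}. Theorem \ref{T.one} does not extend word for word to trajectories travelled several times. The two axes and the rhombus through the four vertices have lengths $4$, $4\sqrt u$ and $4\sqrt{1+u}$, and each Pythagorean triple gives an ellipse in which these three numbers are commensurable.

The proofs do give a uniform estimate in this setting. Suppose that three closed trajectories, from three distinct families, have the same length and at most $n$ bounces each. Proposition \ref{P.height} and Theorem \ref{T.David} give $N\ll D^4(\log n)^4$ for the largest order $N$, while Proposition \ref{P.count}(ii) gives $D\ll N^{1/20}$. So the three families have periods $\ll(\log n)^5$, whatever the ellipse. We have not removed the dependence on $n$. By Proposition \ref{P.count}(ii), a bound for torsion which is polynomial in the degree and independent of the curve would remove it, and would make Theorem \ref{T.comm} uniform.

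\medskip

{\tt The exceptional ellipses}. We have not computed the constants, and we do not know whether the finite set in Theorem \ref{T.one} is empty. The constants of Proposition \ref{P.height} can be read off from its proof. An explicit list would also require an explicit form of Theorem \ref{T.HP} for the sets considered here.

\end{document}
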